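\documentclass[12pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\newcommand{\pp}{\mathbb{P}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\oo}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Pol}{Pol}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator*{\Res}{Res}

\title{Linear Syzygies of All Special Embeddings\\ of a General Curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $L$ be an arbitrary special line bundle on a general curve $C$, with
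$h^0(L) = r + 1$ and $h^1(L) = s$. We prove that $K_{p,1}(C, L) = 0$ for
$p \geq r/(s + 1)$. When the Brill--Noether number is small, this bound is within one
of optimal, and we also determine the remaining Betti numbers up to an explicit error.
The case $L = K_C$ is Voisin's theorem on canonical curves.
\end{abstract}

\section{Introduction}

Let $C$ be a general complex curve of genus $g \geq 2$, and $L$ be a line bundle of degree $d$ on $C$.
Write
\[h^0(L) = r + 1 \geq 2, \qquad h^1(L) = s = g - d + r, \qquad \rho = g - (r + 1)s.\]
The Brill--Noether theorem tells us which such line bundles exist: we must have $\rho \geq 0$,
and they then move in a family of dimension $\rho$. One would like to know in addition:
\emph{What are the equations of the image of $C$ in $\pp^r$, and what are the relations among them?}

\medskip

When $L$ is general, Larson's Maximal Rank Theorem \cite{larson} counts the equations of each degree.
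It leaves open two larger problems. The first is to count syzygies as well as equations.
The second is to treat \emph{every} $L$, as the Brill--Noether and Gieseker--Petri theorems do.
Statements of the second kind, known as \emph{strong} maximal rank statements \cite{af},
are the ones used to construct divisors on the moduli space of curves.

The syzygies that begin with quadrics are also governed by restriction maps.
If $L$ is basepoint free and $f \colon C \to \pp^r$ is the associated map, consider, for $p \geq 1$,
\[\nu_p \colon H^0\big(\Omega^{p - 1}_{\pp^r}(p + 1)\big) \to H^0\big(f^* \Omega^{p - 1}_{\pp^r}(p + 1)\big).\]
The map $\nu_1$ restricts quadrics to $C$. In the notation of Green \cite{green}, the kernel of $\nu_p$ is
$K_{p,1}(C, L)$, the $p$th term of the \emph{linear strand} of the minimal free resolution,
and its cokernel is $K_{p-1,2}(C, L)$.
Aprodu and Farkas \cite{af}, and Farkas and Ortega \cite[Section~5]{fo}, conjectured that in a suitable range
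$\nu_p$ is injective for every $L$ whenever a count of dimensions predicts it.
For $\rho = 0$, this count predicts injectivity exactly when
\begin{equation} \label{predicted}
p \geq \frac{r + 2}{s + 1} - 1.
\end{equation}

For $L = K_C$, the prediction is Green's conjecture for general curves, proved by Voisin \cite{v1, v2}.
Farkas and Kemeny \cite{fk} proved the secant conjecture for general nonspecial line bundles.
For a general special line bundle, Wang \cite{wang} showed that $K_{p,1}(C, L) = 0$ when $p \geq r/2$.
Results covering every $L$ in a positive-dimensional family of special line bundles have mostly concerned $p = 1$;
see Farkas, Jensen, and Payne \cite{fjp}; Liu, Osserman, Teixidor i Bigas, and Zhang \cite{lotz};
and Robu \cite{robu}.
Our main result applies to all special line bundles, and has the slope predicted by \eqref{predicted}:

\begin{thm} \label{thm:vanishing}
Let $C$ be a general curve. Then for every line bundle $L$ on $C$ with $h^0(L) = r + 1 \geq 2$
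and $h^1(L) = s \geq 1$, we have
\[K_{p,1}(C, L) = 0 \quad \text{for} \quad p \geq \frac{r}{s + 1}.\]
\end{thm}

Write $\ell(L)$ for the \emph{length of the linear strand}, i.e.\ the largest $p$ with
$K_{p,1}(C, L) \neq 0$, or $0$ if there is none.

\begin{cor} \label{cor:length}
In the setting of Theorem~\ref{thm:vanishing}, if $L$ is basepoint free, then
\[\left\lfloor \frac{r + 1 - \lfloor \rho / s \rfloor}{s + 1} \right\rfloor - 1
\ \leq \ \ell(L) \ \leq \ \left\lceil \frac{r}{s + 1} \right\rceil - 1.\]
If $\rho < s$, these bounds differ by at most one. If moreover $r \equiv 0$ or $-1$ modulo $s + 1$, they are equal.
\end{cor}

For smaller $p$, the map $\nu_p$ need not have maximal rank for every $L$,
for example because special $L$ have extra secant planes.
We bound the failure when $\rho \leq r$. This range contains the range $\rho < r - 2$ of
the Strong Maximal Rank Conjecture of \cite{af}.

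\begin{thm} \label{thm:rank}
Let $C$ be a general curve. Then for every $L$ as in Theorem~\ref{thm:vanishing} with $\rho \leq r$,
and every $p \geq 1$,
\[\min\big(\dim \ker \nu_p, \ \dim \coker \nu_p\big) \leq \big(4s(s - 1) + \rho\big) \binom{r}{p - 1}.\]
Consequently, the rank of $\nu_p$ is at least $1 - 8s/r - 2\rho/(sr)$ times the largest rank
allowed by the dimensions of its source and target.
\end{thm}

Thus, as $s/r$ and $\rho/g$ tend to zero, all the maps $\nu_p$ are asymptotically of maximal rank,
uniformly in $L$. For $L = K_C$ the error term vanishes, and we recover Voisin's theorem,
which is not used in the proof.

When $\rho$ is large, one expects vanishing for smaller $p$ than Theorem~\ref{thm:vanishing} provides.
Here we bound the dimension of the locus of exceptions, independently of the genus.
Nonspecial line bundles are allowed.

\begin{thm} \label{thm:dim}
Let $C$ be a general curve, let $1 \leq p < r$, and suppose $s = g - d + r \geq 0$. Then the locus
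\[\{L \in \Pic^d C : h^0(L) = r + 1 \ \text{and} \ K_{p,1}(C, L) \neq 0\}\]
is empty or has dimension less than $(r + 1)(\lceil r/p \rceil - 1 - s)$.
\end{thm}

These results fall short of the full conjectures of \cite{af, fo}. In particular, for $s \geq 2$
we do not decide the case of equality in \eqref{predicted}, which asks whether the virtual Koszul divisors
of Farkas \cite{farkas} are actual divisors. The degeneration we use should not be expected to do so:
our limit curves are sections of degenerate K3 surfaces, and sections of K3 surfaces
already violate maximal rank for $(g, r, d) = (10, 4, 12)$ \cite{fp}.

Our argument specializes $C$ to a cuspidal rational curve, as in the proof of the Brill--Noether theorem
by Eisenbud and Harris \cite{eh}. We have no control over the limit of $L$. The main point is that none is needed:
for \emph{any} line bundle on such a curve, integrating the products in the Petri map produces
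an $(s + 1)$-dimensional osculating scroll with the same linear strand.
All of these scrolls can then be compared with a single one, whose syzygies we bound using residues.

The scroll is a degenerate form of the projectivization of a Lazarsfeld--Mukai bundle \cite{laz}.
For $L = K_C$ it is the tangent developable of a rational normal curve. That surface was proposed as a route to
Green's conjecture by O'Grady and by Buchweitz and Schreyer, and the program was carried out by
Aprodu, Farkas, Papadima, Raicu, and Weyman \cite{afprw}; see also Raicu and Sam \cite{rs}.
For $s = 1$, the vector bundle in Section~\ref{sec:residues} is essentially the one underlying their Koszul modules.

\paragraph{Notation:} For a graded $\cc$-algebra $A$ generated by a finite-dimensional space $A_1$, and $p \geq 1$,
we write $K_{p,1}(A) = \Tor_p^{\Sym A_1}(A, \cc)_{p + 1}$. This is the kernel of the Koszul differential
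\[\frac{\wedge^p A_1 \otimes A_1}{\wedge^{p + 1} A_1} \to \wedge^{p - 1} A_1 \otimes A_2,\]
so it depends only on $A$ in degrees at most $2$. For a linear series $V \subseteq H^0(L)$ on an integral curve $X$,
we write $K_{p,1}(V)$ when $A$ is the algebra generated by $V$, and $K_{p,1}(X, L)$ when $V = H^0(L)$.
Then $K_{p,1}(V) \subseteq K_{p,1}(X, L)$, and the dimension of $K_{p,1}(V)$ is upper semicontinuous in families.
We write $\Pol_k$ for the space of polynomials of degree at most $k$ in one variable, and set throughout
\[m = s + 1 \quad \text{and} \quad n = p + 1.\]

\paragraph{Organization:}
Section~\ref{sec:degenerations} reduces our problem to cuspidal rational curves.
In Section~\ref{sec:scrolls} we construct the scroll, and convert its syzygies into
tuples of polynomials satisfying congruences along the diagonals.
In Section~\ref{sec:residues} we bound the number of such tuples.
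Theorems~\ref{thm:vanishing} and~\ref{thm:rank} and Corollary~\ref{cor:length} are proved in
Section~\ref{sec:general}, and Theorem~\ref{thm:dim} in Section~\ref{sec:families}.

\section{Degenerations \label{sec:degenerations}}

In this section, we follow an arbitrary linear series to a singular curve.

\begin{defi}
A \emph{cuspidal curve} is an integral projective curve with normalization $\pp^1$,
all of whose singularities are ordinary cusps.
\end{defi}

The arithmetic genus of a cuspidal curve is its number of cusps.
Fix one, $X_0$, of genus $g$. It has planar singularities, so it admits a smoothing
$\mathcal{X} \to \operatorname{Spec} \cc[[\tau]]$. Let $C^*$ be the geometric generic fiber.

\begin{prop} \label{prop:specialize}
Let $(L, V)$ be a linear series of degree $d$ and dimension $r \geq 1$ on $C^*$, with $s = g - d + r \geq 1$.
Then there exist a cuspidal curve $X$, a line bundle $L'$ on $X$, and an integer $e \geq 0$, with
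\[h^0(L') = r + 1 + e, \qquad h^1(L') = s + e, \qquad \dim K_{p,1}(X, L') \geq \dim K_{p,1}(V) \ \text{ for all $p$}.\]
If $\rho = g - (r + 1)s \leq r$, then $e = 0$.
\end{prop}
\begin{proof}
After a finite base change, $(L, V)$ is defined over $\cc((\tau))$.
The surface $\mathcal{X}$ is Cohen--Macaulay with isolated singularities, hence normal.
Extend $L$ to a reflexive sheaf $\mathcal{L}$ on $\mathcal{X}$.
It is flat over the base and has depth $2$ at closed points, so its restriction $\mathcal{L}_0$ to $X_0$
is torsion free of rank one, with $\chi(\mathcal{L}_0) = r + 1 - s$.

The lattice $\cV = V \cap H^0(\mathcal{L})$ is saturated in $H^0(\mathcal{L})$, so it reduces to a subspace
$V_0 \subseteq H^0(\mathcal{L}_0)$ of dimension $r + 1$.
Trivialize $\mathcal{L}$ at the generic point of $X_0$, whose local ring in $\mathcal{X}$ we denote by $B$.
The Koszul differential
\[\frac{\wedge^p \cV \otimes \cV}{\wedge^{p + 1} \cV} \to \wedge^{p - 1} \cV \otimes B\]
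maps a free $\cc[[\tau]]$-module to a torsion free one. Its kernel is therefore saturated, has rank
$\dim K_{p,1}(V)$, and reduces to a subspace of $K_{p,1}(V_0)$ of that dimension.

A torsion free module of rank one over the local ring of an ordinary cusp is isomorphic either to the ring
or to its normalization. Thus $\mathcal{L}_0$ is the pushforward of a line bundle $L'$ from a partial normalization $X$
of $X_0$. Since $L'$ and $\mathcal{L}_0$ have the same cohomology, this proves the first assertion.

For the second, write $g' \leq g$ for the genus of $X$, and $d' = \deg L'$ and $r' = r + e$.
No section of $L'$, pulled back to $\pp^1$, vanishes to order exactly one over a cusp.
Each cusp thus has ramification weight at least $r'$, and the Pl\"ucker formula gives
$r' g' \leq (r' + 1)(d' - r')$. Equivalently, $(r + 1 + e)(s + e) \leq g'$.
As $g' \leq (r + 1)s + \rho$, the inequality $e \geq 1$ would force $\rho \geq r + s + 2$.
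\end{proof}

\section{Osculating Scrolls \label{sec:scrolls}}

In this section, $X$ is a cuspidal curve, and $L$ is any line bundle on $X$ with
$h^0(L) = r + 1 \geq 2$ and $h^1(L) = s \geq 1$. We write $V = H^0(L)$, and fix a basis
$\eta_1, \ldots, \eta_s$ of $H^0(\omega_X \otimes L^{-1})$.
Choosing a coordinate $z$ on $\pp^1$ and a rational trivialization of $L$,
we regard the elements of $V$, and the $\eta_a$, as elements of $\cc(z)$.

For $v \in V$, the form $v \eta_a \, dz$ is a section of $\omega_X$. It is regular away from the cusps,
where it has at worst double poles and no residues. It is therefore exact.

\begin{defi}
Let $R$ be the graded $\cc$-subalgebra of the polynomial ring $\cc(z)[\xi_0, \xi_1, \ldots, \xi_s]$ generated by
\[R_1 = \Big\{v \xi_0 + \sum_{a = 1}^s y_a \xi_a \ : \ v \in V, \ y_a \in \cc(z), \ y_a' = v \eta_a\Big\}.\]
\end{defi}

The map $R_1 \to V$ is surjective, and its kernel is spanned by $\xi_1, \ldots, \xi_s$.
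Hence $\dim R_1 = r + s + 1$. We first show that $R$ has the same linear strand as $X$.

\begin{lm} \label{lm:cusp}
Let $q \in R_2$.
\begin{enumerate}
\item If the coefficient of $\xi_0^2$ in $q$ is zero, then the coefficient of each $\xi_0 \xi_a$ lies in $V$.
\item If $q$ does not involve $\xi_0$, then its coefficients are constant.
\end{enumerate}
\end{lm}
\begin{proof}
Write $q$ as a sum of squares of elements of $R_1$, and collect their coefficients into vectors
$\mathbf{v}, \mathbf{y}_1, \ldots, \mathbf{y}_s$ of rational functions. Then $\mathbf{y}_a' = \eta_a \mathbf{v}$.
Up to factors of $2$, the coefficients of $q$ are the dot products
$\mathbf{v} \cdot \mathbf{v}$, $\mathbf{v} \cdot \mathbf{y}_a$, and $\mathbf{y}_a \cdot \mathbf{y}_b$.

For the first part, $\mathbf{v} \cdot \mathbf{y}_a$ is a rational section of $L$ which is regular away from the cusps.
At a cusp, let $t$ be a local coordinate on $\pp^1$, and use a local generator of $L$ as trivialization.
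The local ring of $X$ consists of the regular functions with no linear term in $t$, and $\omega_X$ is generated by $dt/t^2$. Thus
\[\mathbf{v} = \mathbf{a} + t^2 \mathbf{b} + O(t^3) \quad \text{and} \quad
\eta_a = \big(\alpha t^{-2} + \beta + O(t)\big) \, dt.\]
Integrating the product gives
\[\mathbf{y}_a = -\alpha t^{-1} \mathbf{a} + \mathbf{c} + t (\alpha \mathbf{b} + \beta \mathbf{a}) + O(t^2)\]
for some constant vector $\mathbf{c}$. Since $\mathbf{v} \cdot \mathbf{v} = 0$, we have $\mathbf{a} \cdot \mathbf{a} = 0$.
The two terms involving $\mathbf{a} \cdot \mathbf{b}$ cancel, leaving
$\mathbf{v} \cdot \mathbf{y}_a = \mathbf{a} \cdot \mathbf{c} + O(t^2)$.
Hence $\mathbf{v} \cdot \mathbf{y}_a \in H^0(X, L) = V$.

For the second part, we have $\mathbf{v} \cdot \mathbf{y}_a = 0$ for all $a$, so
$(\mathbf{y}_a \cdot \mathbf{y}_b)' = \eta_a \, \mathbf{v} \cdot \mathbf{y}_b + \eta_b \, \mathbf{v} \cdot \mathbf{y}_a = 0$.
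\end{proof}

\begin{prop} \label{prop:lift}
We have $K_{p,1}(X, L) \simeq K_{p,1}(R)$ for all $p \geq 1$.
\end{prop}
\begin{proof}
For $0 \leq j \leq s$, let $I^j$ be the intersection of $R$ with the prime ideal
$(\xi_{j + 1}, \ldots, \xi_s)$ of $\cc(z)[\xi_0, \ldots, \xi_s]$. We claim that
\begin{equation} \label{ideal}
I^j_k = \sum_{a > j} \xi_a R_{k - 1} \quad \text{for} \quad k = 1, 2.
\end{equation}
An element of $I^j_1$ has $v = 0$, so its coefficients are constant, which settles $k = 1$.
Let $q \in I^j_2$. By Lemma~\ref{lm:cusp}, the coefficient $v_a$ of $\xi_0 \xi_a$ in $q$ lies in $V$;
it is zero for $a \leq j$. Lift $v_a$ to $\lambda_a \in R_1$. Then $q - \sum_{a > j} \xi_a \lambda_a$
lies in $I^j_2$ and does not involve $\xi_0$. By Lemma~\ref{lm:cusp} again, it is a constant linear combination of
monomials $\xi_a \xi_b$ with $a > j$ and $b \geq 1$. This proves \eqref{ideal}.

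Now let $R^j = R / I^j$. Then $R^s = R$, and $R^0$ is the algebra generated by $V$.
For $j \geq 1$, the ring $R^j$ is a domain and $\xi_j \in R^j_1$ is nonzero. The minimal free resolution of $R^j$
therefore reduces modulo $\xi_j$ to that of $R^j / \xi_j R^j$.
By \eqref{ideal}, the surjection $R^j / \xi_j R^j \to R^{j - 1}$ is an isomorphism in degrees at most $2$. Hence
\[K_{p,1}(R^j) \simeq K_{p,1}(R^j / \xi_j R^j) \simeq K_{p,1}(R^{j - 1}). \qedhere\]
\end{proof}

The next lemma expresses that $\operatorname{Proj} R$ is swept out by the osculating $s$-planes of a rational curve.

\begin{lm} \label{lm:osculate}
There is an injective $\cc$-linear map $u \colon R_1 \to \cc(z)$ with the following property.
If $Q \in \Sym^2 R_1$ maps to zero in $R_2$, then the symmetric function $(u \otimes u)(Q) \in \cc(z_1, z_2)$
vanishes to order at least $2m$ along $z_1 = z_2$.
\end{lm}
\begin{proof}
The $\eta_a$ are linearly independent over $\cc$, so their Wronskian is nonzero.
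We may thus choose $w_1, \ldots, w_s \in \cc(z)$ so that the functions
$c_{k,l} = \sum_a w_a^{(k)} \eta_a^{(l)}$ satisfy $c_{0,l} = 0$ for $l \leq s - 2$, and $c_{0,s - 1} = 1$.
From $c_{k,l}' = c_{k + 1,l} + c_{k,l + 1}$, we obtain
\[c_{k,l} = 0 \ \text{ if } k + l \leq s - 2, \qquad c_{k,l} = (-1)^k \ \text{ if } k + l = s - 1.\]
The matrix $(c_{k,l})_{0 \leq k, l \leq s - 1}$ is thus invertible, so the Wronskian of the $w_a$ is nonzero.

For $\lambda = v \xi_0 + \sum y_a \xi_a$, set $u(\lambda) = \sum w_a y_a$. Differentiating repeatedly,
\[u(\lambda)^{(k)} = \sum_a w_a^{(k)} y_a \ \text{ for } k \leq s - 1, \qquad
u(\lambda)^{(s)} = \sum_a w_a^{(s)} y_a + (-1)^{s - 1} v.\]
If $u(\lambda) = 0$, these equations give $y_a = 0$ and $v = 0$; so $u$ is injective.
They also show that, for $k \leq s$, the function $u(\lambda)^{(k)}$ is the value of the linear form $\lambda$
at a point of $\cc(z)^{s + 1}$ that does not depend on $\lambda$.

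Let $Q$ map to zero in $R_2$, and write $F = (u \otimes u)(Q)$. Evaluating the zero quadratic form,
after polarization, on pairs of these points, we find that $\partial_{z_1}^k \partial_{z_2}^l F$ vanishes on the diagonal for all $k, l \leq s$.
Suppose $F$ is nonzero and vanishes to order exactly $\mu$ along the diagonal.
Then $\partial_{z_1}^k \partial_{z_2}^l F$ is nonzero on the diagonal whenever $k + l = \mu$.
Hence $\mu \geq 2s + 1$. Since $F$ is symmetric, $\mu$ is even, and so $\mu \geq 2s + 2 = 2m$.
\end{proof}

\begin{defi}
Let $U \subset \cc(z)$ be a finite-dimensional subspace, and regard elements of $U^{\otimes n}$ as functions of $z_1, \ldots, z_n$.
We write $\cS(U)$ for the space of tuples $(f_1, \ldots, f_n)$ of elements of $U^{\otimes n}$ such that:
\begin{enumerate}
\item $f_i(z_{\sigma(1)}, \ldots, z_{\sigma(n)}) = \operatorname{sgn}(\sigma) \cdot f_{\sigma(i)}(z_1, \ldots, z_n)$ for every permutation $\sigma$;
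\item $f_1 + \cdots + f_n = 0$; and
\item $f_i - f_j$ vanishes to order at least $2m$ along $z_i = z_j$, for all $i \neq j$.
\end{enumerate}
\end{defi}

(Tuples of polynomials satisfying the third condition are the multiderivations of the braid arrangement
studied by Terao \cite{terao}; we shall not need that theory.)

\begin{prop} \label{prop:tuples}
We have $\dim K_{p,1}(X, L) \leq \dim \cS(\Pol_{r + s})$.
\end{prop}
\begin{proof}
Let $U = u(R_1)$, which has dimension $r + s + 1$. Via $u$, an element of $\wedge^p R_1 \otimes R_1$ is a function
$F(z_1, \ldots, z_{n - 1}; z_n) \in U^{\otimes n}$ that is alternating in its first $n - 1$ arguments. Set
\[f_i = (-1)^{n - i} F(z_1, \ldots, \widehat{z_i}, \ldots, z_n; z_i).\]
These satisfy the first condition. They are all equal exactly when $F$ is alternating in all its arguments,
i.e.\ when $F \in \wedge^{p + 1} R_1$. Moreover $f_n - f_{n - 1}$ is the symmetrization of $F$ in its last two arguments,
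which up to a nonzero scalar is the Koszul differential of $F$ in $\wedge^{p - 1} R_1 \otimes \Sym^2 R_1$.

If $F$ represents an element of $K_{p,1}(R)$, Lemma~\ref{lm:osculate} therefore gives the third condition for
$f_n - f_{n - 1}$, and hence by symmetry for all pairs. Subtracting the average of the $f_i$ from each of them,
we obtain an injection $K_{p,1}(R) \hookrightarrow \cS(U)$.
By Proposition~\ref{prop:lift}, it remains to show $\dim \cS(U) \leq \dim \cS(\Pol_{r + s})$.

Translate $z$ so that $0$ is a general point. Then $U$ has a basis $u_k = z^k + O(z^{k + 1})$, for $0 \leq k \leq r + s$.
The products $u_{k_1}(z_1) \cdots u_{k_n}(z_n)$ have distinct monomials as their lowest terms.
So the lowest homogeneous part of the Taylor series of any nonzero element of $U^{\otimes n}$ lies in $\Pol_{r + s}^{\otimes n}$.
Filter $\cS(U)$ by the order of vanishing of a tuple at the origin. All three conditions pass to homogeneous parts, so
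the associated graded space embeds in $\cS(\Pol_{r + s})$.
\end{proof}

\section{Residues \label{sec:residues}}

In this section, we bound $\dim \cS(\Pol_{r + s})$. Let $\pp^n$ be the space of nonzero polynomials $P(t) \in \Pol_n$ up to scale.
On it, consider the complex
\begin{equation} \label{complex}
\oo(-m) \xrightarrow{\ P^s \ } \Pol_{sn} \otimes \, \oo(-1) \xrightarrow{\ h \, \mapsto \, P h' - s P' h \ } \Pol_{mn - 2} \otimes \, \oo.
\end{equation}
The second map has the stated target because the coefficient of $t^{mn - 1}$ in $Ph' - sP'h$ cancels. Since
\begin{equation} \label{exact}
\frac{P h' - s P' h}{P^m} \, dt = d\left(\frac{h}{P^s}\right),
\end{equation}
its kernel at every point of $\pp^n$ is the line spanned by $P^s$.

\begin{defi}
We write $\cN$ and $\cG$ for the image and cokernel of the second map in \eqref{complex}.
\end{defi}

These are vector bundles of ranks $sn$ and $n - 1$, and $\det \cG = \oo(s(n - 1))$.

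\begin{prop} \label{prop:residue}
There is an injection $\cS(\Pol_{r + s}) \hookrightarrow H^0(\cG^\vee(r - n))$.
\end{prop}
\begin{proof}
Let $(f_1, \ldots, f_n) \in \cS(\Pol_{r + s})$. Write $P = \prod_i (t - z_i)$, and for $\omega \in \Pol_{mn - 2}$ set
\[\gamma_i = \Res_{t = z_i} \frac{\omega \, dt}{P^m} \quad \text{and} \quad \Psi(\omega) = \sum_{i = 1}^n f_i \gamma_i.\]
Then $\Psi(\omega)$ is an alternating rational function of $z_1, \ldots, z_n$, regular away from the diagonals.

Near a general point of $z_i = z_j$, the sum $\gamma_i + \gamma_j$ is a contour integral around both points, so is regular,
as are the $\gamma_k$ with $k \neq i, j$. The function $\gamma_i$ has a pole of order at most $2m - 1$ there. Writing
\[f_i \gamma_i + f_j \gamma_j = f_j (\gamma_i + \gamma_j) + (f_i - f_j) \gamma_i,\]
we see that $\Psi(\omega)$ has no pole. It is thus an alternating polynomial.

The form $\omega \, dt / P^m$ is regular at $t = \infty$, so $\sum \gamma_i = 0$, and
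$\Psi(\omega) = \sum_{i \geq 2} (f_i - f_1) \gamma_i$. As $z_1 \to \infty$ with the other variables fixed and distinct,
$\gamma_i = O(z_1^{-m})$ for $i \geq 2$. Hence $\Psi(\omega)$ has degree at most $r + s - m = r - 1$ in each variable, and
\[\Phi(\omega) = \frac{\Psi(\omega)}{\prod_{i < j} (z_i - z_j)}\]
is a symmetric polynomial of degree at most $r - n$ in each variable. Equivalently, it is a polynomial of
total degree at most $r - n$ in the coefficients of $P$, i.e.\ a section of $\oo_{\pp^n}(r - n)$.

We have thus defined a map $\Phi \colon \Pol_{mn - 2} \otimes \, \oo \to \oo(r - n)$.
Exact forms have no residues, so by \eqref{exact} it kills $\cN$, and gives a section of $\cG^\vee(r - n)$.

Suppose $\Phi = 0$. At any point with distinct coordinates, evaluating $\Psi$ on the polynomial
$\omega = P^m / ((t - z_i)(t - z_j))$ gives $(f_i - f_j)/(z_i - z_j) = 0$.
The $f_i$ are then all equal, and their sum is zero, so they vanish.
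\end{proof}

\begin{defi}
We write
\[E(r) = \binom{r}{p - 1} \frac{(r - p)(r + 2 - mn)}{n} \quad \text{and} \quad
T(r) = \sum_{j \geq 2} \binom{s}{j} \binom{r + 1}{n - j}.\]
\end{defi}

\begin{prop} \label{prop:cohomology}
If $r \leq mp$, then $H^0(\cG^\vee(r - n)) = 0$. If $r \geq mn - 2$, then
\[h^0(\cG^\vee(r - n)) \leq E(r) + T(r).\]
\end{prop}
\begin{proof}
Set $k = r - n - s(n - 1) = r - mp - 1$, so that $\cG^\vee(r - n) \simeq (\wedge^{n - 2} \cG)(k)$.
Since $\cG$ is the quotient of a trivial bundle by $\cN$, we have a resolution
\[0 \to \mathcal{F}_{n - 2} \to \cdots \to \mathcal{F}_0 \to \wedge^{n - 2} \cG \to 0,
\quad \text{where} \quad \mathcal{F}_i = \wedge^{n - 2 - i} \Pol_{mn - 2} \otimes \Sym^i \cN.\]
Since $\cN$ is the quotient of a sum of copies of $\oo(-1)$ by the subbundle $\oo(-m)$,
for $i \geq 1$ we also have exact sequences
\begin{equation} \label{sym}
0 \to \oo(k - m - i + 1)^{\oplus a_i} \to (\Sym^i \cN)(k) ^{\sim} \to (\Sym^i \cN)(k) \to 0,
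\end{equation}
in which the middle term, written with a tilde, is $\Sym^i \Pol_{sn} \otimes \, \oo(k - i)$, and $a_i = \dim \Sym^{i - 1} \Pol_{sn}$.
Line bundles on $\pp^n$ have no cohomology in degrees $1, \ldots, n - 1$.
So \eqref{sym} gives $H^i(\mathcal{F}_i(k)) = 0$ for $1 \leq i \leq n - 2$.
If $r \leq mp$, then $k < 0$ and $H^0(\mathcal{F}_0(k)) = 0$ as well. This proves the first assertion.

Now suppose $r \geq mn - 2$, i.e.\ $k \geq s - 2$. We claim $H^{i + 1}(\mathcal{F}_i(k)) = 0$ for $0 \leq i \leq n - 2$.
This is clear for $i = 0$. For $i \geq 1$, by \eqref{sym}, the only possible contribution is from
$H^n(\oo(k - m - n + 3))$ when $i = n - 2$; this group vanishes because $k - m - n + 3 \geq -n$.
Hence $H^1(\cG^\vee(r - n)) = 0$. From the sequences
\[0 \to \cG^\vee \to \oo^{\oplus (mn - 1)} \to \cN^\vee \to 0 \quad \text{and} \quad
0 \to \cN^\vee \to \oo(1)^{\oplus (sn + 1)} \to \oo(m) \to 0,\]
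we conclude that
\[h^0(\cG^\vee(r - n)) \leq (mn - 1) \binom{r}{n} - (sn + 1) \binom{r + 1}{n} + \binom{r + s + 1}{n}.\]
The last term equals $\binom{r + 1}{n} + s \binom{r + 1}{n - 1} + T(r)$. Finally,
\begin{multline*}
(mn - 1) \binom{r}{n} - sn \binom{r + 1}{n} + s \binom{r + 1}{n - 1} \\
= \binom{r}{n - 2} \frac{r - n + 1}{n(n - 1)} \big[(mn - 1)(r - n + 2) - sn(r + 1)\big],
\end{multline*}
and the expression in brackets is $(n - 1)(r + 2 - mn)$. So this quantity is $E(r)$.
\end{proof}

\section{General Curves \label{sec:general}}

In this section, we combine the preceding results. Since the universal variety of linear series is proper over
the moduli space of curves, the locus of curves carrying a linear series $V$ of degree $d$ and dimension $r$ with
$\dim K_{p,1}(V) > b$ is closed. Any upper bound on $\dim K_{p,1}(V)$ that holds for all such series on $C^*$
therefore holds for all such series on a general curve. Only finitely many $(r, d, p)$ are relevant for special line bundles,
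so we may impose these bounds simultaneously.

\begin{proof}[Proof of Theorem~\ref{thm:vanishing}]
Suppose $r \leq (s + 1)p$. Let $V$ be a linear series of degree $d$ and dimension $r$ on $C^*$, and let
$X$, $L'$, and $e$ be as in Proposition~\ref{prop:specialize}. Then $r + e \leq (s + e + 1)p$.
Propositions~\ref{prop:tuples}, \ref{prop:residue}, and~\ref{prop:cohomology}, applied with $(r + e, s + e)$ in place of $(r, s)$,
give $K_{p,1}(X, L') = 0$. Thus $K_{p,1}(V) = 0$.
\end{proof}

If $\rho \leq r$, then $e = 0$. The same argument then shows that on a general curve, for every $L$ and $p$,
\begin{equation} \label{upper}
\dim K_{p,1}(C, L) \leq h^0(\cG^\vee(r - n)).
\end{equation}
We compare this with the following standard count.

\begin{lm} \label{lm:count}
Let $L$ be basepoint free on a general curve $C$, and $1 \leq p \leq r$. The source and target of $\nu_p$ have dimensions
\[\binom{r}{p - 1} \frac{(r + 1)(r + 2)}{p + 1} \quad \text{and} \quad
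\binom{r}{p - 1} \left(2d + 1 - g - \frac{(p - 1)d}{r}\right).\]
In particular,
\[\dim \ker \nu_p - \dim \coker \nu_p = E(r) - \rho \binom{r - 1}{p - 1}.\]
\end{lm}
\begin{proof}
Write $V = H^0(L)$. The source is $(\wedge^p V \otimes V) / \wedge^{p + 1} V$, which has the stated dimension.
The target is $H^0(\wedge^{p - 1} M \otimes L^2)$, where $M = f^* \Omega_{\pp^r}(1)$ has rank $r$ and determinant $L^{-1}$. By Serre duality,
\[H^1(\wedge^{p - 1} M \otimes L^2)^\vee = H^0(\wedge^{r - p + 1} M \otimes K_C \otimes L^{-1})
\subseteq \wedge^{r - p} V \otimes H^0(M \otimes K_C \otimes L^{-1}).\]
The last factor is the kernel of the Petri map $V \otimes H^0(K_C \otimes L^{-1}) \to H^0(K_C)$, which vanishes for every $L$
on a general curve \cite{gieseker}. Riemann--Roch now gives the dimension of the target.
The final formula follows by substituting $g = s(r + 1) + \rho$ and $d = mr + \rho$.
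\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:length}]
The upper bound is Theorem~\ref{thm:vanishing}. Let $p$ be the claimed lower bound, which we may suppose is positive.
Then $j = r + 2 - mn \geq \lfloor \rho / s \rfloor + 1$, so $sj > \rho$. Also $r \geq mn - 1$, so $r - p \geq sn$. Therefore
\[E(r) \geq sj \binom{r}{p - 1} > \rho \binom{r - 1}{p - 1},\]
and $K_{p,1}(C, L) \neq 0$ by Lemma~\ref{lm:count}. If $\rho < s$, the two bounds are
$\lfloor (r + 1)/m \rfloor - 1$ and $\lceil r/m \rceil - 1$, which gives the remaining assertions.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rank}]
Since $\rho \leq r$, the curve $C$ has no linear series of degree $d - 1$ and dimension $r$. So $L$ is basepoint free, and $\nu_p$ is defined.
If $r \leq mp$, then $\nu_p$ is injective by Theorem~\ref{thm:vanishing}. We therefore suppose $r > mp$, and set
$r' = \max(r, mn - 2)$; note that $r' \leq r + s$.

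If $r \geq mn - 2$, then \eqref{upper}, Proposition~\ref{prop:cohomology}, and Lemma~\ref{lm:count} give
\[\dim \coker \nu_p \leq T(r') + \rho \binom{r - 1}{p - 1}.\]
If $r < mn - 2$, then $E(r') = 0$, and so
\[\dim \ker \nu_p \leq h^0(\cG^\vee(r - n)) \leq h^0(\cG^\vee(r' - n)) \leq T(r').\]

It remains to bound $T(r')$. This counts the $n$-element subsets of a set of size $r' + s + 1$ that contain at least two of $s$ marked elements.
Hence $T(r') \leq \binom{s}{2} \binom{r' + s - 1}{p - 1}$. For $N \geq r$, we have
\[\binom{N + 1}{p - 1} \Big/ \binom{N}{p - 1} = 1 + \frac{p - 1}{N + 2 - p} \leq 1 + \frac{1}{s}.\]
As $r' + s - 1 \leq r + 2s$ and $(1 + 1/s)^{2s} < 8$, we obtain $T(r') \leq 4s(s - 1) \binom{r}{p - 1}$. This proves the first assertion.

For the second, we use $r > mp$ in Lemma~\ref{lm:count}. Since $p + 1 \leq 2p < 2r/m$, we have $(r + 1)(r + 2)/(p + 1) > mr/2$. Also,
\[2d + 1 - g - \frac{(p - 1)d}{r} = mr + (r - mp + 2) + \rho \cdot \frac{r + 1 - p}{r} > mr.\]
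The source and target thus both have dimension greater than $\frac{mr}{2} \binom{r}{p - 1}$, and
\[\frac{2 \big(4s(s - 1) + \rho\big)}{mr} \leq \frac{8s}{r} + \frac{2\rho}{sr}. \qedhere\]
\end{proof}

\section{Families of Line Bundles \label{sec:families}}

In this section, we prove Theorem~\ref{thm:dim}. A large family of linear series must degenerate to series with
basepoints, and removing these raises the speciality until Theorem~\ref{thm:vanishing} applies.

Let $\mathcal{P}$ be a Poincar\'e bundle on $C \times \Pic^d C$, trivial along $\{x\} \times \Pic^d C$ for some $x \in C$.
Write $\pi$ for the projection to $\Pic^d C$, and $\theta$ for an ample class there. We use two results of Fulton and Lazarsfeld:
\begin{itemize}
\item If $D$ is an effective divisor on $C$ of large degree, the bundle $(\pi_* \mathcal{P}(D))^\vee$ is ample
(\cite{fl}; see also \cite[Chapter~VII]{acgh}).
\item If $\mathcal{E}$ is a nef $\mathbb{Q}$-twisted vector bundle on a projective variety of dimension $k$, then $\deg c_k(\mathcal{E}) \geq 0$
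\cite[Theorem~8.2.1]{pag}.
\end{itemize}

\begin{proof}[Proof of Theorem~\ref{thm:dim}]
Let $j = \lceil r/p \rceil - 1 - s$. If $j \leq 0$, then $s \geq 1$ because $p < r$, and the locus is empty by Theorem~\ref{thm:vanishing}.

Otherwise, suppose the locus contains an irreducible subvariety of dimension $N = j(r + 1)$.
Let $Y$ be its closure in the projective variety $G^r_d(C)$ of linear series.
By semicontinuity, $K_{p,1}(V) \neq 0$ for every $(L, V) \in Y$.
The map $Y \to \Pic^d C$ is generically injective, so $\theta^N \cdot Y > 0$.

Let $\cV$ be the tautological bundle on $Y$, which is a subbundle of the pullback of $\pi_* \mathcal{P}(D)$.
Choose distinct points $x_1, \ldots, x_j \in C$, and consider the bundle of rank $N$ on $Y$ given by
\[\mathcal{E} = \bigoplus_{i = 1}^j \cV^\vee \otimes \mathcal{P}|_{x_i}.\]
Each $\mathcal{P}|_{x_i}$ is numerically trivial, so $\mathcal{E}$ is a quotient of the pullback of an ample bundle on $\Pic^d C$.
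Hence $\mathcal{E}\langle -\epsilon \theta \rangle$ is nef for small rational $\epsilon > 0$.
The classes $\theta^k \cdot Y$ are represented by effective $\mathbb{Q}$-cycles, and so
\[\deg c_N(\mathcal{E}) = \sum_{k = 0}^N \epsilon^k \, c_{N - k}(\mathcal{E}\langle -\epsilon \theta \rangle) \cdot \theta^k \cdot Y
\geq \epsilon^N \, \theta^N \cdot Y > 0.\]
The section of $\mathcal{E}$ given by evaluation at the $x_i$ must therefore vanish at some $(L, V) \in Y$.

Then $V \subseteq H^0(L')$, where $L' = L(-x_1 - \cdots - x_j)$, and so $K_{p,1}(C, L') \neq 0$.
Write $h^0(L') = r + 1 + e$ with $e \geq 0$; then $h^1(L') = s + j + e \geq 1$. But
\[p(s + j + e + 1) = p \lceil r/p \rceil + pe \geq r + e,\]
which contradicts Theorem~\ref{thm:vanishing}.
\end{proof}

\end{document}
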